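# Two-sided Buy-at-Bulk Network Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** A commodity is produced at some points of a metric space and consumed at others, and any unit may serve any demand. Moving $y$ units over distance $\ell$ costs $\ell\,\varphi(y)$, where $\varphi$ is concave. Finding the cheapest flow is the single-commodity buy-at-bulk problem, also known as branched transport. Constant-factor approximations for a single sink date from 2001. With many sources and many sinks, the best guarantee known to us is $O(\log n)$.

We give a deterministic polynomial-time constant-factor approximation. The algorithm never looks at $\varphi$: it outputs one flow that is within a constant factor of optimal for every concave $\varphi$. Its LP consolidation step, which resembles that of Alijani et al. for two-sided facility location, can be applied at every distance scale without a loss per scale.

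## 1 Introduction

Pipelines, freight lines and power grids carry interchangeable goods from many producers to many consumers. They have economies of scale, so it pays to gather small shipments onto trunk lines and split them near their destinations. Gilbert [10] formulated the design of such networks in 1967, and Xia [20] developed it as a branching form of optimal transport.

The designer must decide *who supplies whom* and *where to build trunks*, and each decision changes the best answer to the other. With a single sink, the first decision disappears. In this paper we make both decisions together.

### 1.1 High-Level Problem Formulation

Each point has a charge, positive for supply and negative for demand, and the charges sum to zero. We must route the supply to the demand. An edge costs its length times a concave function $\varphi$ of the flow on it. We call this *Two-sided Buy-at-Bulk*.

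Linear $\varphi$ gives the transportation problem, and a fixed price per used edge captures Steiner tree and Steiner forest. The function $\varphi(y)=\min(y,M)$ gives *Two-sided Rent-or-Buy*, which is the core of the general problem.

### 1.2 Our Results

Sections 3 and 4 give a constant-factor approximation for Two-sided Rent-or-Buy (Theorem 4). Section 5 deduces our main result (Theorem 6): in deterministic polynomial time, we find a single flow whose cost is at most $C$ times the optimum for every concave $\varphi$ simultaneously. Here $C$ is an absolute constant. It is very large, and we have not tried to reduce it. The problem is APX-hard, so a constant factor is the best one can expect.

**Techniques.** Our rounding resembles the scheme of Alijani, Banerjee, Gollapudi, Kollias and Munagala [2]. They strengthen an LP for two-sided markets and show that a fractional facility can either be rescaled or lies next to a saturated node. They then choose a well-separated set of saturated nodes and move whole facilities onto them. Supply and demand move together, so balance survives and only distances suffer.

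Our algorithm also has a dichotomy and a consolidation step. A ball is saturated if it holds enough LP mass, and we consolidate around well-separated saturated balls. Two obstacles remain.

First, we need a handle on the unsaturated regions. We show that if charge is nowhere concentrated, then trunks save only a constant factor over renting (Lemma 1). This gives the inequalities that strengthen our LP.

Second, one consolidation is not enough. A cluster whose supply and demand almost cancel leaves a small residue, and such residues must be gathered again at a larger scale. Paying for the LP at every scale would lose a logarithm. We consolidate a cluster only when little LP mass leaves it, and we prevent later clusters from cutting through its surroundings. The costs of all scales then sum to a constant times the LP value (Lemma 3).

### 1.3 Related Work

**Buy-at-bulk.** The tree embedding approach of Awerbuch and Azar [5], combined with [8], gives an $O(\log n)$ approximation for our problem. For a single sink, Guha, Meyerson and Munagala [14] obtained a constant, and Goel and Post [11] found one tree that is good for all concave functions. If every source has a prescribed destination, rent-or-buy has a constant approximation, due to Kumar, Gupta and Roughgarden [18]. With prescribed destinations and general concave costs, Andrews [4] ruled out a constant under a standard complexity assumption. So we cannot fix a pairing and call a multicommodity algorithm.

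**Supplies and demands.** With a fixed price per edge, our problem is point-to-point connection, which has a 2-approximation [12, 15]. Its variant with surplus supply is studied in [9, 15, 21]. Ravi and Sinha [19] combined facility location with one cable type. Recent preprints give constant factors for that model with hard facility capacities [22] and with several cable types [23]. To our knowledge, no earlier result gives a constant for general concave costs, or even for rent-or-buy, when amounts are prescribed at many points on both sides.

**Borrowed tools.** Gathering demand before buying trunks comes from [14, 17]. Paying for connections with moats is from Goemans and Williamson [12]. Contracting balls, while buying paths to keep the contracted metric faithful, follows [18]. Lemma 1 adapts Lipschitz truncation from analysis [1]. We solve the LP by round-or-cut, as in [3, 6]. Section 5 follows the layering of Goel and Post [11], and Lemma 5 is in the spirit of Hassin, Ravi and Salman [16].

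## 2 Problem Statement

Let $(V,d)$ be a metric space with $n\ge3$ points, and let $E$ be the set of pairs of points. After scaling, distances between distinct points are positive integers. Each point $v$ has an integer charge $b(v)$, given in binary. The charges sum to zero and are not all zero. Points of charge zero serve as junctions.

**Flows and costs.** A flow is an antisymmetric function $f$ on ordered pairs, with $\operatorname{div}f(u)=\sum_v f(u,v)$. It is *feasible* if $\operatorname{div}f=b$. For a nondecreasing concave $\varphi$ with $\varphi(0)=0$, which may jump at zero, let
$$\mathrm{cost}_\varphi(f)=\sum_{e\in E}d_e\,\varphi(|f_e|).$$
The minimum over feasible flows is $\mathrm{OPT}_\varphi$. Since $\varphi$ is subadditive, instances on graphs reduce to their shortest-path metrics.

**Notation.** For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$. For $F\subseteq E$, let $d(F)$ be its total length. Let $d_F$ be the shortest-path pseudometric in which the edges of $F$ have length zero. Write $\langle\pi,c\rangle=\sum_v\pi(v)c(v)$. For a pseudometric $D$ and a vector $c$ with sum zero, LP duality gives
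$$\|c\|_D:=\min\Big\{\sum_e D_e|f_e| : \operatorname{div}f=c\Big\}=\max\{\langle\pi,c\rangle:\pi\text{ is 1-Lipschitz for }D\}.$$
If $c$ is integral, so is some optimal flow.

### 2.1 Two-sided Rent-or-Buy

For a positive integer $M$, write $\mathrm{cost}_M$ and $\mathrm{OPT}_M$ for the case $\varphi(y)=\min(y,M)$. A solution can be described by a set $F$ of *bought* edges. Flow on $F$ is free and all other flow pays *rent*, so the total cost is $M\,d(F)+\|b\|_{d_F}$.

### 2.2 Hardness of Approximation

Let $\varphi(y)=1$ for $y>0$. Give one terminal charge $-(k-1)$ and give $k-1$ other terminals charge $1$. This is Steiner tree, which is NP-hard to approximate within any factor below $96/95$ [7]. Giving the $i$-th terminal pair charges $\pm2^i$ yields Steiner forest [15].

## 3 Linear Programming Relaxation

In Sections 3 and 4 we divide all charges by $M$, so that edges are bought at flow $1$.

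**Variables.** There is one variable $x_e\ge0$ per edge, and the objective is $d\cdot x=\sum_e d_ex_e$. A feasible flow $f$ corresponds to the point $x^f_e=\min(|f_e|,1)$, whose objective value is the cost of $f$. An inequality is *valid* if every $x^f$ satisfies it. For example, the cut inequalities
$$x(\partial S)\ge\min(|b(S)|,1)\tag{1}$$
are valid.

### 3.1 Integrality Gap and Stronger LP Formulation

The inequalities (1) have an $\Omega(\log n)$ gap (Appendix A), because they miss the cost of gathering scattered charge. We now derive stronger ones. Fix the constants
$$\beta=150000,\qquad \varepsilon=\frac1{2\beta},\qquad \delta=\frac{\varepsilon}{110}.$$
A *scale* is an integer power of $11$, and $R_0=1/11$.

Let $D$ be a pseudometric on $V$, and let $B_D(v,R)=\{u:D(u,v)<R\}$. An edge *touches* a set if it has an end in that set. A *test function* for $(v,R)$ is a 1-Lipschitz function $h$ with
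$$0\le h(u)\le\max(R-D(u,v),0)\quad\text{for all }u.$$
For a scale $R$, the pair $(v,R)$ is *thin* if $|\langle h,b\rangle|\le R$ for every test function, and *thick* otherwise. Two linear programs decide which. The LP mass near $v$ is
$$W_D(v,R;x)=\sum_{e\text{ touches }B_D(v,R)}x_e\min(D_e,R).$$

**Lemma 1.** *Let $\pi\ge0$ be 1-Lipschitz for $D$, with maximum $\tau$. Suppose $(v,R)$ is thin for every $v$ and every scale $R\le\pi(v)/8$. Then every feasible flow $f$ satisfies*
$$|\langle\pi,b\rangle|\le\beta X,\qquad\text{where }X=\sum_{e\text{ touches }\{\pi>0\}}x^f_e\min(D_e,\tau).$$

**High level idea.** If $\pi$ were constant across bought edges, the rent would bound $\langle\pi,b\rangle$. We lower $\pi$ to make this true. The change is confined to balls whose total radius is paid for by bought edges, and thinness bounds its effect.

*Proof.* Call $e$ bought if $|f_e|\ge1$. Let $D^f$ be the shortest-path pseudometric in which bought edges have length zero and other edges have length $D_e$. Put $\Lambda=528$ and
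$$\pi'(v)=\min_u\big(\pi(u)+\Lambda D^f(u,v)\big).$$
Then $0\le\pi'\le\pi$, the function $\pi'$ is $\Lambda$-Lipschitz for $D$, and it agrees at the two ends of each bought edge. Since $\langle\pi',b\rangle=\sum_{uv\in E}f(u,v)(\pi'(u)-\pi'(v))$, we get $|\langle\pi',b\rangle|\le\Lambda X$. It remains to handle $h=\pi-\pi'$, which is nonnegative and $(\Lambda+1)$-Lipschitz.

Suppose $h(v)>0$. Let $u$ attain the minimum in $\pi'(v)$, and put $r_v=2(\pi(v)-\pi(u))/\Lambda$. Then
$$h(v)\le\Lambda r_v/2,\qquad r_v\le2\pi(v)/\Lambda,\qquad D^f(u,v)<r_v/2,\qquad D(u,v)\ge r_v.$$
Follow a simple $D^f$-shortest path from $v$ to $u$ until it first leaves $B_D(v,r_v)$. Over the edges traversed, the values $\min(D_e,r_v)$ sum to at least $r_v$, and the unbought edges contribute less than $r_v/2$. Hence
$$\sum_{e\text{ bought, touches }B_D(v,r_v)}\min(D_e,r_v)>r_v/2.\tag{2}$$
Since $r_v\le\pi(v)\le\tau$, this ball lies in $\{\pi>0\}$, and each term of (2) is at most the corresponding term of $X$.

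Scan these balls by decreasing radius, keeping each one that is disjoint from those already kept. Let the kept balls have centers $v_1,\dots,v_k$ and radii $r_1,\dots,r_k$. An edge touches at most two of them, so (2) gives $\sum_j r_j\le4X$.

Let $R_j$ be the scale in $[3r_j,33r_j)$. Then $R_j\le66\pi(v_j)/\Lambda=\pi(v_j)/8$, so $(v_j,R_j)$ is thin. Let $c_j(u)=\max(R_j-D(u,v_j),0)$. Every $v$ with $h(v)>0$ has an index $j$ with $r_j\ge r_v$ and $D(v,v_j)<2r_j$. For that index $c_j(v)\ge r_v$, so $h\le\Lambda\max_jc_j$.

Define $H_0=0$ and $H_j=\min(h,\Lambda\max_{i\le j}c_i)$, so that $H_k=h$. Each $H_j$ is $(\Lambda+1)$-Lipschitz, and $0\le H_j-H_{j-1}\le\Lambda c_j$. Thus $(H_j-H_{j-1})/(2\Lambda+2)$ is a test function for $(v_j,R_j)$. Summing over $j$,
$$|\langle h,b\rangle|\le(2\Lambda+2)\sum_jR_j\le1058\cdot132\,X.$$
Finally, $528+1058\cdot132<\beta$. ∎

A *zone* is a pair $(D,a)$, where $D$ is an integer-valued pseudometric on $V$ and $a\in V$ is its *root*. For a scale $R$, the pair $(v,R)$ is *remote* if $8R\le D(v,a)$. The zone is *unsaturated* for $x$ if $W_D(v,R;x)<R/\beta$ for every remote pair with $R\ge R_0$.

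**Lemma 2.** *Let $(D,a)$ be unsaturated for $x\ge0$. In polynomial time, we can either find a valid inequality with nonnegative coefficients that $x$ violates, or verify that*
$$\|b\|_D\le2\beta\sum_eD_ex_e.\tag{3}$$

*Proof.* For $R\le1$, the ball $B_D(v,R)$ is the class $S_v=\{u:D(u,v)=0\}$, and $(v,R)$ is thin exactly when $|b(S_v)|\le1$. Also, if $D(v,a)>0$ then $(v,R_0)$ is remote. So a thick remote pair with $R<R_0$ yields one with $R=R_0$. We test all remote pairs with $R\ge R_0$, of which there are polynomially many.

*Case 1: some remote pair is thick.* Choose such a pair $(v,R)$ with the smallest $R\ge R_0$. We claim that the inequality $W_D(v,R;\cdot)\ge R/\beta$, which $x$ violates, is valid.

If $R=R_0$, then $|b(S_v)|>1$, and (1) gives $W_D(v,R;x^f)\ge R$. Otherwise, take a test function $h$ with $|\langle h,b\rangle|>R$. If $R'\le h(w)/8$, then $R'<R$ and
$$8R'\le R-D(v,w)\le D(v,a)-D(v,w)\le D(w,a).$$
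So $(w,R')$ is remote, and it is thin by minimality. Lemma 1 applied to $h$ gives $R<\beta\,W_D(v,R;x^f)$.

*Case 2: all remote pairs are thin.* Take a 1-Lipschitz $\pi$ with $\langle\pi,b\rangle=\|b\|_D$ and $\pi(a)=0$. Its positive and negative parts are 1-Lipschitz and at most $D(\cdot,a)$, so Lemma 1 applies to both. Hence (3) is a valid inequality, and we check whether $x$ satisfies it. ∎

### 3.2 Structural Characterization of LP Solutions

The next lemma splits any fractional solution into unsaturated zones at constant cost. Its construction does not use the charges.

**Lemma 3 (Structural Characterization).** *There is an absolute constant $C_1$ with the following property. Given $x\ge0$, we can find in polynomial time an edge set $F$ and zones $(D_1,a_1),\dots,(D_k,a_k)$ such that:*

1. $d(F)+\sum_j\sum_e x_eD_j(e)\le C_1\,(d\cdot x)$;
2. $\|b\|_{d_F}\le\sum_j\|b\|_{D_j}$;
3. *every zone is unsaturated for $x$.*

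## 4 Rounding the LP Relaxation

We prove Lemma 3 and then complete the algorithm.

**High level idea.** We work upward through the scales. Saturated balls become seeds, and nearby seeds are connected. A connected group stays active as long as much LP mass leaves its neighborhood, and this mass pays for it. Once we find a light cut around the group, we move everything inside to one point. That move defines a zone. We also contract a larger neighborhood, so that later cuts keep away from this one.

### 4.1 Consolidating Charges

The procedure maintains three objects.

- A set $F$ of bought edges, initially empty.
- A *home* map $\sigma:V\to V$, initially the identity. The *current distance* is $D(u,v)=d_F(\sigma u,\sigma v)$.
- A partition of $V$ into *blocks*. Each block $K$ has an *anchor* $a_K\in K$ and a *reach* $\rho_K$, and is active or inactive. Initially the blocks are inactive singletons of reach zero.

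Let $q$ be the shortest-path pseudometric obtained from $d$ by making edges inside blocks free. Blocks only merge and $F$ only grows, so $q$ and $d_F$ never increase.

There is one round for each scale $R=R_0,11R_0,\dots$, up to the first scale with $3R\ge\operatorname{diam}(V)$. The following invariants hold at the start of round $R$.

- **(I1)** Each edge of $F$ lies inside a block. The map $\sigma$ sends each block into itself and fixes its anchor. Consequently $q\le d_F$ and $q\le D$.
- **(I2)** Each block has $\rho_K\le R$. Each $u\in K$ has an *access path* to $a_K$ inside $K$, whose edges outside $F$ have total length at most $\rho_K$.

**Phase 1 (seeds).** While some $v$ has $W_D(v,R;x)>\varepsilon R$ and $D(v,a_K)>3R$ for every active block $K$, call $v$ a *seed* and activate its block.

A seed is within current distance $R$ of its own anchor. So the seeds of one round are more than $2R$ apart, and their balls $B_D(v,R)$ are disjoint.

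**Phase 2 (connections).** Each active block starts as its own *group*. A *route* is a sequence of distinct blocks with an edge joining each consecutive pair. Its length is the total length of those edges. To *buy* a route, we add these edges and the access paths of their ends to $F$. We then activate all its blocks and merge them, with their groups, into one group. We apply the following rules until neither applies.

- **(a)** If two groups are within $q$-distance $16R$, buy a shortest route between a closest pair of groups. Its interior blocks are inactive.
- **(b)** Otherwise, for each inactive block within $q$-distance $8R$ of an active one, fix a shortest route to it from the set of active blocks. If the inactive blocks on one of these routes have total reach greater than $R$, buy that route.

Each step activates a block or merges groups, so the phase ends. For a group $\Gamma$, let $U_r(\Gamma)=\{v:q(v,\Gamma)\le r\}$, which is a union of blocks. Since (a) no longer applies, the sets $U_{8R}(\Gamma)$ are disjoint.

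The anchors of $\Gamma$ and all edges bought for it are connected by $F$ inside its blocks. Since (b) no longer applies, each vertex of $U_{8R}(\Gamma)$ can reach any of these anchors inside $U_{8R}(\Gamma)$ with unbought length at most $11R$. Indeed, its route has length at most $8R$, crossing the inactive blocks costs at most $2R$, and the active block costs at most $R$.

**Phase 3 (closing).** All groups are processed simultaneously. For a group $\Gamma$, choose one of its anchors $a$.

If some $r\in[3R,4R]$ has $x(\partial U_r(\Gamma))\le\delta$, we *close* the set $S=U_r(\Gamma)$. Define $\sigma_S(u)=\sigma(u)$ for $u\in S$ and $\sigma_S(u)=a$ for $u\notin S$. We record the zone $(D_S,a)$, where
$$D_S(u,v)=d_F(\sigma_Su,\sigma_Sv),$$
and we put $\rho_S=11R$. Then we set $\sigma(u)=a$ for all $u\in S$. If there is no such $r$, the group *survives*.

In both cases, $U_{8R}(\Gamma)$ becomes a single block with anchor $a$ and reach $11R$. It is active exactly when the group survived. This restores (I1) and (I2).

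In the last round, any group has $U_{3R}(\Gamma)=V$ and therefore closes. After that round we perform one *final closing*, with $S=V$ and with any anchor as root.

**Proof of Lemma 3(2).** Let $\pi$ be 1-Lipschitz for the final $d_F$, and hence for every earlier $d_F$. The quantity $\langle\pi\circ\sigma,b\rangle$ starts at $\langle\pi,b\rangle$. It ends at zero, because the charges sum to zero. Closing $S$ decreases it by
$$\sum_{u\in S}b(u)\big(\pi(\sigma u)-\pi(a)\big)=\langle\pi\circ\sigma_S,b\rangle\le\|b\|_{D_S}.$$
Summing over closings proves the claim. ∎

### 4.2 Bounding the Cost

Let $n_R$ be the number of active blocks at the end of Phase 1 of round $R$, and let $T=\sum_R Rn_R$. Round $R$ ends with at most $n_R$ groups. So the reaches of all blocks ever created sum to at most $11T$, and
$$\sum_{S\text{ closed}}\rho_S\,x(\partial S)\le11\delta T.\tag{4}$$
The final closing contributes nothing here, as $\partial V$ is empty. Define
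$$L_e=d_e+\sum_{S\text{ closed},\ e\in\partial S}\rho_S.$$
Closing $S$ moves each home in $S$ by at most $\rho_S$ in $d_F$. If both ends of $e$ lie in $S$, then $D_e=0$ from then on. Hence $D_e\le L_e$ at all times, and (4) gives
$$\sum_ex_eL_e\le d\cdot x+11\delta T.\tag{5}$$
Each block counted in $T$ either holds a seed or survived the previous round. We charge the two kinds separately.

**Survivors.** If $\Gamma$ survives round $R$, then
$$\delta R\le\int_{3R}^{4R}x(\partial U_r(\Gamma))\,dr.$$
An edge $e$ contributes at most $x_e\min(R,d_e)$ to this integral, and it contributes for at most two groups per round. The rounds with $R\le d_e$ therefore charge it at most $2.2\,x_ed_e$.

If $e$ contributes in a round with $R>d_e$, then both its ends lie in $U_{8R}(\Gamma)$. They share a block afterwards, so $e$ never contributes again. The total charge to $e$ is thus at most $4x_ed_e$. A survivor of round $R$ adds $11R$ to $T$, so survivors add at most $44(d\cdot x)/\delta$ in all.

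**Seeds.** A seed $v$ of round $R$ has $\varepsilon R<W_D(v,R;x)$. An edge $e$ contributes at most $x_e\min(R,L_e)$ to this mass, and it contributes for at most two seeds per round. The rounds with $R\le L_e$ charge it at most $2.2\,x_eL_e$.

Suppose $e$ contributes in a round with $R>L_e$. Both its ends are then within current distance $2R$ of the seed, so they lie in $U_{3R}(\Gamma)$ for the seed's group $\Gamma$. They now stay in an active block until they are closed together, after which $D_e=0$. At the start of any intervening round $R'$, they are within current distance $R'$ of an active anchor. Seeds of that round are more than $3R'$ from this anchor, so $e$ touches none of their balls.

Thus $e$ never contributes again, and its total charge is at most $5x_eL_e$. By (5), seeds add at most
$$\frac5\varepsilon(d\cdot x+11\delta T)=\frac5\varepsilon(d\cdot x)+\frac T2$$
to $T$. Combining the two bounds gives
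$$T\le90\,(d\cdot x)/\delta.\tag{6}$$

**Proof of Lemma 3(1).** For a purchase in Phase 2, let $s$ be the total reach of the blocks it activates. Rule (a) costs at most $18R+2s$, and it is used at most $n_R$ times in round $R$. Rule (b) costs at most $9R+2s\le11s$. A block is activated at most once, since it is replaced at the end of that round. Hence $d(F)\le18T+121T=139T$.

Now fix an edge $e$. If neither end lies in $S$, then $D_S(e)=0$. If exactly one does, then $D_S(e)\le\rho_S$. The first closed set containing both ends has $D_S(e)\le L_e$, and later ones have $D_S(e)=0$. By (4) and (5),
$$\sum_S\sum_ex_eD_S(e)\le d\cdot x+22\delta T.$$
Together with (6), this proves the claim. ∎

### 4.3 The Zones Are Unsaturated

**Proof of Lemma 3(3).** Fix a zone $(D_S,a)$ and a remote pair $(v,R)$ with $R\ge R_0$. Since $D_S(v,a)\ge8R$, we have $v\in S$. If $S$ closes in round $R_S$, then $8R\le11R_S$, so $R\le R_S$. For the final closing, $8R\le\operatorname{diam}(V)$. In both cases, round $R$ began before the zone was recorded.

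We define a starting time by cases.

- **Case A.** Before $S$, the vertex $v$ was in a set closed in a round of scale at least $R$. Let $S'$ be the last such set, and start at the end of its round.
- **Case B.** Otherwise, start at the beginning of round $R$.

The *period* runs from this time until the zone is recorded. All rounds in it have scale at least $R$, and no set closed during it contains $v$. Let $F^\circ,\sigma^\circ,D^\circ$ denote the state at its start, and put $p=\sigma^\circ(v)$. Below, $F$ denotes the bought edges at its end.

Call a vertex *wired* if, during the period, it is the anchor of an active block or an end of a newly bought edge.

*Claim. Every wired vertex $w$ has $d_{F^\circ}(p,w)>3R$.*

Suppose not. Then $q(v,w)\le3R$ throughout the period. From the round in which $w$ becomes wired until its group closes, $w$ belongs to a group $\Gamma$ and is connected by bought edges to the anchors of $\Gamma$. In each such round $R'$, we have $v\in U_{3R'}(\Gamma)$.

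If this group closed in an earlier round than $S$, the closed set would contain $v$, which is impossible. This already settles the final closing. For any other zone, $w$ belongs to a group in the round in which $S$ closes. By disjointness, that is the group of $S$. Then $w$ is connected to $a$ by $F$, so $D_S(v,a)\le3R$. This contradiction proves the claim.

A path from $p$ uses no new edge before it reaches a wired vertex. So $d_F(p,w)=d_{F^\circ}(p,w)$ whenever $d_F(p,w)\le3R$.

Call $u$ *moved* if $u\notin S$ or if $u$ lies in a set closed during the period. For a moved vertex, $\sigma_S(u)$ is $a$ or is wired, so $D_S(v,u)>3R$. For an unmoved vertex, $\sigma_S(u)=\sigma^\circ(u)$. Therefore the ball $Z=B_{D_S}(v,R)$ consists of unmoved vertices and is contained in $B_{D^\circ}(v,R)$.

*Case A.* Let $S'$ be closed by the group $\Gamma'$ in round $R'\ge R$. At the end of Phase 2 of that round, the function $\min(q(\cdot,\Gamma'),16R')$ is constant on every block and on every group. It is therefore 1-Lipschitz for $d_{F^\circ}$. It vanishes at $p$ and exceeds $3R'$ outside $S'$.

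Vertices outside $S'$ have their homes outside $S'$, so $Z\subseteq S'$. The vertices of $S'$ share a block with $v$, so they are unmoved and all have home $p$. Thus $Z=S'$, and
$$W_{D_S}(v,R;x)\le R\,x(\partial S')\le\delta R.$$

*Case B.* By the claim, at the end of Phase 1 of round $R$, every active anchor was at current distance more than $3R$ from $v$. Since that phase stopped, $W_{D^\circ}(v,R;x)\le\varepsilon R$.

Consider an edge $e=uw$ with $u\in Z$. If $w$ is unmoved or $D^\circ_e\ge R$, then $\min(D_S(e),R)\le\min(D^\circ_e,R)$. Otherwise, $w$ is a moved vertex of $Y=B_{D^\circ}(v,2R)$. Then $e\in\partial S$, or $e\in\partial S_1$ for a set $S_1$ that meets $Y$ and was closed during the period.

There is at most one such set. Let $S_1\subseteq U_{4R'}(\Gamma_1)$ be the first, closed in round $R'\ge R$. The set $Y$ has $q$-diameter less than $4R$, so $Y\subseteq U_{8R'}(\Gamma_1)$. Hence no other set closed in that round meets $Y$, and afterwards $Y$ lies in a single block. Any later closed set that meets $Y$ would contain $v$.

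Both $\partial S$ and $\partial S_1$ have $x$-weight at most $\delta$. We conclude that
$$W_{D_S}(v,R;x)\le(\varepsilon+2\delta)R<R/\beta.\qquad∎$$

### 4.4 Final Steps and Running Time

There are $O(\log\operatorname{diam}(V))$ rounds, and each consists of polynomially many shortest-path computations. This completes the proof of Lemma 3.

We use the central-cut ellipsoid method [13, Theorem 3.2.1] in the following form. Given a ball containing a closed convex set $P$ and a number $\nu>0$, it makes polynomially many queries $x$ of polynomial size. If each query is answered by a halfspace that contains $P$ and has $x$ on its boundary, the method ends with an ellipsoid of volume at most $\nu$ that contains $P$.

**Theorem 4.** *There is an absolute constant $\alpha$ such that, for every positive integer $M$, we can find in deterministic polynomial time a set $F$ with $M\,d(F)+\|b\|_{d_F}\le\alpha\,\mathrm{OPT}_M$.*

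*Proof.* We continue to work with charges divided by $M$. Let $x^*=x^f$ for an optimal flow $f$. The original charges and distances are integers, so $d\cdot x^*\ge1/M$. Put $\eta=1/(M\,d(E))$ and $P=x^*+[0,\eta]^E\subseteq[0,2]^E$. Every $y\in P$ has $d\cdot y\le2\,d\cdot x^*$ and satisfies every valid inequality with nonnegative coefficients.

Run the ellipsoid method with $\nu=\eta^{|E|}/2$. If a query $x$ has a negative coordinate, cut on that coordinate. Otherwise, apply Lemma 3, and then apply Lemma 2 to each zone. If this produces a violated inequality, cut in its direction. If it does not, then
$$d(F)+\|b\|_{d_F}\le d(F)+2\beta\sum_j\sum_ex_eD_j(e)\le2\beta C_1\,(d\cdot x).$$
In that case, store $F$ and answer with the halfspace $\{y:d\cdot y\le d\cdot x\}$.

Since $P$ has volume greater than $\nu$, some answer fails to contain $P$. That answer must be of the last kind, and its query satisfies $d\cdot x\le2\,d\cdot x^*$. The cheapest stored set therefore proves the theorem with $\alpha=4\beta C_1$. ∎

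## 5 General Concave Costs

We return to the original integer charges. A vector is *balanced on* $H\subseteq E$ if it sums to zero on each connected component of $(V,H)$. For a flow $g$, let $\operatorname{lin}(g)=\sum_ed_e|g_e|$.

**High level idea.** As $M$ grows, rent-or-buy solutions buy less and rent more. We choose a sequence of them in which both quantities change geometrically, and we pass the charges from each bought network to the next. The following lemma makes each such step cheap in both length and rent.

**Lemma 5.** *Let $H'\subseteq H\subseteq E$, and let $c$ be an integer vector balanced on $H$. Suppose $d(H)\le\ell$ and $\|c\|_{d_{H'}}\le\mu$, where $\ell>0$. In polynomial time, we can find an integral flow $g$ such that $c-\operatorname{div}g$ is balanced on $H'$, $\operatorname{lin}(g)\le3\mu$, and $d(\operatorname{supp}g)\le5\ell$.*

*Proof.* Suppose $\mu<\ell$. Take an integral minimum-cost flow for $c$ in which $H'$ is free, and let $g$ be its part outside $H'$. Then $d(\operatorname{supp}g)\le\operatorname{lin}(g)\le\mu<\ell$.

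Otherwise let $Q=\lfloor\mu/\ell\rfloor\ge1$, so that $Q\ell\le\mu\le2Q\ell$. Route $c$ on a spanning forest of $H$. Orient each edge and reduce its flow modulo $Q$, obtaining a flow $g'$. Then $\operatorname{lin}(g')\le Q\ell\le\mu$.

Every entry of $c'=c-\operatorname{div}g'$ is divisible by $Q$, and $\|c'\|_{d_{H'}}\le2\mu$. So $c'$ has a minimum-cost flow, with $H'$ free, whose values are multiples of $Q$. Its part $g''$ outside $H'$ has $\operatorname{lin}(g'')\le2\mu$ and $d(\operatorname{supp}g'')\le2\mu/Q\le4\ell$. Take $g=g'+g''$. ∎

**Theorem 6.** *There is a deterministic polynomial-time algorithm that outputs a feasible flow $f$ with*
$$\mathrm{cost}_\varphi(f)\le192\,\alpha\cdot\mathrm{OPT}_\varphi$$
*for every nondecreasing concave $\varphi$ with $\varphi(0)=0$.*

*Proof.* Let $N$ be the total supply. Apply Theorem 4 for every power of two $M\le2N$. Add $\emptyset$ and $E$ to the resulting list of edge sets.

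Label each set $F$ by the pair $(d(F),\|b\|_{d_F})$, rounding nonzero entries up to powers of $8$. Repeatedly discard a set whose label is at least another remaining label in both coordinates. We are left with sets $F_1,\dots,F_m$ whose labels $(\ell_j,\mu_j)$ satisfy
$$\mu_1=0,\qquad \ell_m=0,\qquad \ell_{j+1}\le\ell_j/8,\qquad \mu_j\le\mu_{j+1}/8.$$
Every integer $M\in[1,N]$ has a power of two in $[M,2M)$, and $\mathrm{OPT}_{2M}\le2\,\mathrm{OPT}_M$. Hence
$$\min_j\,(M\ell_j+\mu_j)\le16\,\alpha\,\mathrm{OPT}_M.\tag{7}$$

Let $H_j=F_j\cup\dots\cup F_m$. Then $d(H_j)\le2\ell_j$ and $\|b\|_{d_{H_j}}\le\mu_j$. In particular, $b$ is balanced on $H_1$. Also $H_m=\emptyset$.

We construct integral flows $g_1,\dots,g_{m-1}$ such that each $c_j=b-\sum_{i<j}\operatorname{div}g_i$ is balanced on $H_j$, and
$$\operatorname{lin}(g_j)\le6\mu_{j+1},\qquad d(\operatorname{supp}g_j)\le10\ell_j.$$
Given $g_1,\dots,g_{j-1}$, the triangle inequality yields
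$$\|c_j\|_{d_{H_{j+1}}}\le\mu_{j+1}+6(\mu_2+\dots+\mu_j)\le2\mu_{j+1}.$$
Lemma 5, applied to $H_{j+1}\subseteq H_j$ with $\ell=2\ell_j$ and $\mu=2\mu_{j+1}$, supplies $g_j$.

Since $c_m$ is balanced on the empty set, it is zero. So $f=\sum_jg_j$ is feasible. Cancel its directed cycles. This keeps $f$ integral, increases no $|f_e|$, and ensures $|f_e|\le N$. For every $M$ and $j$,
$$\mathrm{cost}_M(f)\le\sum_{i<j}\operatorname{lin}(g_i)+M\sum_{i\ge j}d(\operatorname{supp}g_i)\le12\,(\mu_j+M\ell_j).$$
By (7), $\mathrm{cost}_M(f)\le192\,\alpha\,\mathrm{OPT}_M$ for all integers $M\in[1,N]$.

Now fix $\varphi$ and any feasible flow $f^*$. After cancelling cycles, $f^*$ is acyclic. The feasible flows that use its edges in the same directions form a polytope with integral vertices, on which the cost is concave. So we may assume that $f^*$ is integral and $|f^*_e|\le N$.

By concavity, there are weights $\lambda_M\ge0$ with $\varphi(y)=\sum_{M=1}^N\lambda_M\min(y,M)$ for all integers $0\le y\le N$. Therefore
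$$\mathrm{cost}_\varphi(f)=\sum_M\lambda_M\mathrm{cost}_M(f)\le192\,\alpha\sum_M\lambda_M\mathrm{cost}_M(f^*)=192\,\alpha\,\mathrm{cost}_\varphi(f^*).\qquad∎$$

The same flow is good for any menu of cable types. The cheapest way to install capacity $y$ is a nondecreasing subadditive function $\varphi(y)$. For $y>0$, the concave function $\psi(y)=\inf_{t>0}(1+y/t)\varphi(t)$ lies between $\varphi(y)$ and $2\varphi(y)$. So only a further factor of $2$ is lost.

## 6 Conclusions

With one interchangeable commodity, buy-at-bulk has a constant approximation in every metric, however many sources and sinks there are.

Three questions remain. The first is whether a small constant can be achieved. The second is whether the simultaneous guarantee can be met by a forest, as it can for one sink [11]; our flow may contain undirected cycles. The third concerns surplus supply, where the algorithm must also choose which supplies to use. That choice depends on $\varphi$, and our proof does not cover it.

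## Appendix A: Integrality Gap Example for Section 3.1

Take the shortest-path metric of an $n$-vertex graph with constant degree $\Delta$ and constant edge expansion $\kappa>0$. In the units of Section 3, give each vertex charge $1/\sqrt n$, except for one root whose charge balances the rest.

Put weight $1/(\kappa\sqrt n)$ on each graph edge, and add weight $2/n$ to each pair containing the root. By symmetry, it suffices to check (1) for sets that avoid the root. Expansion handles sets of size at most $n/2$, and the pairs at the root handle larger sets. The diameter is $O(\log n)$, so this solution costs $O(\sqrt n)$.

Now consider a flow of cost at most $\sqrt n\log n$. The set $Z$ consisting of the root and the ends of bought edges has size $O(\sqrt n\log n)$. Only $O(n^{3/4}\log n)$ vertices lie within distance $\frac14\log_\Delta n$ of $Z$. The function $d(\cdot,Z)$ is 1-Lipschitz and vanishes on bought edges, so the rent is at least $\langle d(\cdot,Z),b\rangle=\Omega(\sqrt n\log n)$. The gap is therefore $\Omega(\log n)$.
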